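# Scaling limit for singular SDEs in a Gaussian free field potential

Claude

*Autonomous unpublished manuscript*

## Abstract

We construct the two-dimensional Brox diffusion, the solution of $dX_t=\frac\gamma2\nabla h(X_t)\,dt+dB_t$ for a Gaussian free field $h$. The drift has regularity just below $-1$, so the equation is scaling critical. For every $\gamma>0$ we prove that the capacities and harmonic potentials of the mollified weight $e^{\gamma h_\varepsilon}$ converge in probability, without renormalization. The limits do not depend on the mollifier and are conformally invariant. For every $\gamma\in(0,2)$ we deduce that the mollified diffusions, accelerated by $\varepsilon^{-\gamma^2/2}$, converge to a diffusion that is symmetric with respect to Gaussian multiplicative chaos. This also determines the long-time behaviour at a fixed mollification scale. The process does not homogenize, and it has a self-similar scaling limit on the scale $t^{2/(4+\gamma^2)}$.

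## 1 Introduction

Homogenization replaces a diffusion in an inhomogeneous medium by a simpler process on large scales. Kremp and Perkowski [KP2] carried out this programme for SDEs with periodic distributional drift and stable noise, building on the solution theory of [DD, CC, KP1]. For Brownian noise they allow drifts of regularity $\beta>-2/3$ and obtain a Brownian limit. Their drift is subcritical, so it is a small perturbation on small scales. It is also periodic, so it averages out on large scales. Their closing remark recalls what can happen without periodicity: Brox's diffusion in a one-dimensional Brownian potential [Br] travels only a distance $(\log t)^2$.

Here we give up both subcriticality and periodicity. Brownian motion is the Gaussian free field (GFF) of the line, so the planar version of Brox's model is
$$dX_t=\tfrac\gamma2\nabla h(X_t)\,dt+dB_t, \tag{1.1}$$
with $h$ the GFF on $\mathbb R^2$. The law of the drift is invariant under diffusive scaling, and there is no scale on which the drift becomes small. Constructing $X$ and finding its long-time behaviour are therefore the same problem.

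The dynamic exponent $2+\gamma^2/2$ was predicted in the physics literature [KLY, BCGL]. For the random walk driven by the discrete GFF, Biskup, Ding and Goswami [BDG] proved recurrence, identified the exponent of the mean exit time, and bounded the resistances up to subpolynomial factors. Ding and Wang [DW] proved tightness for a lattice model with small $\gamma$. To our knowledge, tightness for general $\gamma$ and uniqueness of the limit were open. For the divergence-free drift $\nabla^\perp h$ the behaviour is different: it is logarithmically superdiffusive, with a Brownian limit [CHT, CMOW, ABK].

We now describe our results. Let $X^\varepsilon$ solve (1.1) with $h$ replaced by a mollification $h_\varepsilon$. Its generator is $\frac12a^{-1}\nabla\cdot a\nabla$ with $a=e^{\gamma h_\varepsilon}$. For **every $\gamma>0$** we prove that the capacities and potentials of $\nabla\cdot a\nabla$ converge in probability to conformally invariant functions of $h$ (Theorem 6.1 and Corollary 6.2).

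For **every $\gamma\in(0,2)$**, the whole range in which $e^{\gamma h}dx$ is a subcritical multiplicative chaos, we prove that
$$\big(X^\varepsilon_{t/\kappa_\varepsilon}\big)_{t\ge0}\Rightarrow (Y_t)_{t\ge0},\qquad \kappa_\varepsilon=\mathrm{const}\cdot\varepsilon^{\gamma^2/2}. \tag{1.2}$$
The quenched laws converge in probability, and the limit does not depend on the mollifier (Theorem 7.3). By scaling we obtain the long-time behaviour under the annealed law,
$$\big(R^{-1}X^1_{R^{2+\gamma^2/2}t/\kappa_1}\big)_{t\ge0}\Rightarrow(Y_t)_{t\ge 0},\qquad R\to\infty. \tag{1.3}$$

Several ideas are borrowed. We use the duality of Keller and Dykhne [Ke, Dy] and Widman's hole filling [Wi]. The use of conformal maps to compare crossings comes from work on Liouville first passage percolation [DF, DDDF]. The variance bound combines Talagrand's hypercontractive method [Ta] with the averaging device of Benjamini, Kalai and Schramm [BKS]. Good annuli, optimal comparison constants and local Cameron–Martin shifts are central to the uniqueness proof of Gwynne and Miller for the Liouville metric [GM2]. The new ingredients are a variance bootstrap that closes for all $\gamma$, and an electrical circuit built into the field that measures local conductances.

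Section 2 contains preliminaries and the strategy. Section 3 proves uniform bounds. Sections 4 and 5 compare two regularizations, and Section 6 deduces convergence of the elliptic problem. Section 7 treats the diffusion and the parabolic equation.

## 2 Preliminaries

This section collects facts about the GFF and about weighted moduli, and ends with an outline of the proof. We fix $\gamma>0$ and write $B(x,r)=x+[-r,r]^2$, $B_r=B(0,r)$ and $r_k=100^{-k}$. Rectangles are axis parallel.

Let $h$ be the whole-plane GFF, with covariance $-\log|x-y|$ modulo constants. We write $h^\circ(x,r)$ for its circle averages and normalize $h^\circ(0,1)=0$. Modulo constants, the law of $h$ is invariant under similarities and under $h\mapsto-h$. For $\phi\in C_c^\infty$, the law of $h+\phi$ modulo constants has the Cameron–Martin density $\exp((h,\phi)_\nabla-\frac12(\phi,\phi)_\nabla)$, where $(h,\phi)_\nabla=-\frac1{2\pi}\int h\Delta\phi$.

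**Definition 2.1.** A *regularization at scale* $\varepsilon\le1$ is a field $h_\varepsilon(x)=\int\rho(x,y)h(y)\,dy$, where $\rho$ is smooth and each $\rho(x,\cdot)$ is a probability density supported in $B(x,\varepsilon)$ and bounded by $\Lambda\varepsilon^{-2}$. Its *weight* is $a=e^{\gamma h_\varepsilon}$.

Constants may depend on $\gamma$ and $\Lambda$, but not on the regularization. For $r\ge\varepsilon$, the function $e^{-\gamma h^\circ(x,r)}a(x+r\,\cdot)$ is again such a weight, at scale $\varepsilon/r$. We refer to this as scaling.

An event is *attached to* $(x,k)$ if it is determined by $h$ modulo constants on $B(x,15r_k)\setminus B(x,r_k/4)$. The next lemma is a special case of [GM1, Lemma 3.1].

**Lemma 2.2.** There is $\eta_0>0$ such that the following holds for events attached to $(x,k)$, for $N$ consecutive values of $k$.

1. If each has probability at least $1-\eta_0$, then fewer than $N/2$ of them occur with probability at most $Cr_N^{10}$.
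2. If each has probability at least $1/4$, then none occurs with probability at most $Ce^{-cN}$.

Call $k$ *good* for $x$ if the event attached to $(x,k)$ occurs. In the situation of part 1, a union bound shows that with probability at least $1-Cr_N$,
$$\text{every }x\in r_{2N+1}\mathbb Z^2\text{ in a given bounded set has at least }N/2\text{ good }k\in(N,2N]. \tag{2.1}$$

Write $\mathcal E(f,g)=\int a\nabla f\cdot\nabla g$ and $\mathcal E(f)=\mathcal E(f,f)$. The modulus of a family $\Gamma$ of curves is
$$\operatorname{Mod}\Gamma=\inf\Big\{\int a\varrho^2:\ \varrho\ge0,\ \int_\ell\varrho\ge1\text{ for all }\ell\in\Gamma\Big\}.$$
We use four classical properties.

- **(M1)** If every curve of $\Gamma$ contains a curve of some $\Gamma_i$, then $\operatorname{Mod}\Gamma\le\sum_i\operatorname{Mod}\Gamma_i$.
- **(M2)** If $\bigcup_i\ell_i$ contains a curve of $\Gamma$ for every choice of $\ell_i\in\Gamma_i$, then $(\operatorname{Mod}\Gamma)^{-1/2}\le\sum_i(\operatorname{Mod}\Gamma_i)^{-1/2}$.
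- **(M3)** For conformal $\Psi$, the modulus of $\Gamma$ for $a\circ\Psi$ equals that of $\Psi\Gamma$ for $a$.
- **(M4)** The modulus of the curves joining two sets is the minimal energy of a function equal to $0$ and $1$ on them. For crossings of a rectangle we call it the *conductance* $\mathcal C(R)$. The horizontal conductance for $a$ is the reciprocal of the vertical conductance for $1/a$.

A *condenser problem* $P$ consists of finitely many disjoint closed connected sets $K_0,\dots,K_m$ with nonempty interior, called electrodes, and of values $V_0,\dots,V_m$ that are not all equal. We require $\mathbb R^2\setminus K_0$ to be bounded. Its *potential* $u$ is the continuous minimizer of $\mathcal E$ subject to $u=V_i$ on $K_i$. Put $\mu=a|\nabla u|^2dx$ and $J=\mathcal E(u)$.

Every competitor $v$ satisfies $\mathcal E(u,v)=J$. Hence, by Cauchy–Schwarz, for bounded $f$ the minimal energy for the weight $e^fa$ satisfies
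$$J^2/\mu(e^{-f})\le J(e^fa)\le\mu(e^f). \tag{2.2}$$
In particular, $\frac d{dt}J(e^{tf}a)|_{t=0}=\mu(f)$. The same holds for conductances. The next lemma also holds if a square is removed from the domain of integration.

**Lemma 2.3.** Let $u'$ be the minimizer under the additional constraint of being constant, with a free value, on a compact set $K$. Then $\min_Ku\le u'|_K\le\max_Ku$. With two such sets, $u'|_{K^+}-u'|_{K^-}\ge\min_{K^+}u-\max_{K^-}u$.

*Proof.* Put $f=u'-u$. If the claim fails, an open interval separates $f(K)$ from $0$, respectively $f(K^+)$ from $f(K^-)$. Let $T$ be truncation to this interval. Then $T\circ f-T(0)$ is an admissible variation for both problems. Thus $\mathcal E(T\circ f)=\mathcal E(f,T\circ f)=0$, although $T\circ f$ is not constant. ∎

Let $A_j=B(x,(j+1)r)\setminus B(x,jr)$. Write $\operatorname{cap}A_j$ for the modulus of the curves crossing $A_j$, and $\operatorname{circ}A_j$ for that of the circuits in $A_j$ around $x$. Set
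$$\Theta(x,r)=\frac{\operatorname{cap}A_1+\operatorname{cap}A_3}{\operatorname{circ}A_2}.$$

**Lemma 2.4.** Let $\Omega$ be the plane, a square, or the exterior of a square, with side longer than $8r$. Let $K\subset\bar\Omega$ be empty, or closed, connected and not contained in $B(x,4r)$. Suppose that $u$ is continuous and constant on $K$, and minimizes the energy in $\Omega$ under variations supported in $B(x,4r)$ that vanish on $K$. Then, with all sets intersected with $\Omega$:

- (a) $(\operatorname{osc}_{B(x,2r)}u)^2\le\mu(A_2)/\operatorname{circ}A_2$.
- (b) $\mu(B(x,r))\le4\Theta(x,r)\,\mu(A_2)$.
- (c) If $K$ meets $B(x,2r)$ or misses $B(x,4r)$, then $\operatorname{osc}_{B(x,2r)}u\le(1-e^{-2\sqrt{\Theta(x,r)}})\operatorname{osc}_{B(x,4r)}u$.

Let $\mathbb W$ be white noise on $\mathbb R^2\times(0,\infty)$. Let $\psi\ge0$ be smooth and radial, supported in the unit disc, with $\int\psi^2=1$. Put
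$$g^I(x)=\int_{\mathbb R^2\times I}t^{-3/2}\psi\Big(\frac{x-y}t\Big)\,\mathbb W(dy,dt),\qquad g=g^{(0,1]}.$$
The covariance of $g$ is nonnegative and equals $-\log|x-y|$ plus a smooth function. Modulo constants,
$$h=g+\big(g^{(1,\infty)}-g^{(1,\infty)}(0)\big), \tag{2.3}$$
and the bracket is a smooth Gaussian field. Passing between $h$ and $g$ therefore changes the logarithm of a conductance by a variable with Gaussian tails.

**Lemma 2.5.** Let $Q$ be a rectangle with two marked boundary arcs, and let $\Psi$ be conformal near $Q$. Let $g_\varepsilon$ and $g'_\varepsilon$ be regularizations of $g$ at scale $\varepsilon$, with $\varepsilon$ small if $\Psi\neq\mathrm{id}$. The conductances between the arcs for $e^{\gamma g_\varepsilon}$ and $e^{\gamma g_\varepsilon'\circ\Psi}$ can be coupled so that all positive and negative moments of their ratio are bounded uniformly in $\varepsilon$.

Lemmas 2.4 and 2.5 are proved in Appendix A.

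### Strategy of the proof

Let $\Sigma$ bound the fluctuations of the logarithm of a conductance at all scales. Hole filling shows that the energy measure decays with exponent $e^{-C\Sigma}$. Hypercontractivity then bounds the variance by the logarithm of the inverse exponent. Thus $\Sigma^2\le C\Sigma$, which gives tightness for every $\gamma$.

For uniqueness we take two regularizations and the best constant $\lambda$ with $\tilde J\le\lambda J$ for all problems. When equality almost holds, the two potentials almost agree in most small squares, and their energy measures have ratio almost $\lambda$. These properties survive local shifts of the field. Using such shifts we build a circuit that applies a nonzero voltage to a small rectangle, which forces the two conductances of that rectangle to have ratio almost $\lambda$. For $\lambda>1$ this contradicts duality. Convergence of the processes then follows from convergence of the Green functions and of the speed measures.

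## 3 Uniform bounds on the conductances

We show that conductances are of order one at every scale, and then derive the elliptic estimates needed later.

**Theorem 3.1.** For every rectangle $R$, either crossing direction and every $p<\infty$, we have $\mathbb E[\mathcal C(R)^p+\mathcal C(R)^{-p}]\le C_{R,p}$.

*Proof.* By Lemma 2.5 it suffices to treat convolution with a fixed radial mollifier. In this proof we fix the additive constant as in (2.3). For horizontal crossings, put
$$F=4\int_{B_{1/4}}\log\mathcal C(B(z,1))\,dz,\qquad\sigma(\varepsilon)^2=\operatorname{Var}F.$$
By (M4) and the symmetries of $h$, we have $\mathbb EF=0$.

*Step 1: from squares to rectangles.* We claim that for every $R$ and $\eta>0$,
$$\mathbb P\big(|\log\mathcal C(R)|>C_{R,\eta}(1+\sigma(\varepsilon))\big)\le\eta. \tag{3.1}$$
For $\varepsilon$ bounded away from $0$ this is clear. By duality and symmetry it suffices to bound the lower tail for horizontal crossings of $R=[-l,l]\times[-b,b]$, and we may work with $g$.

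Every crossing of $B(z,1)$, $z\in B_{1/4}$, contains a crossing of $Q=[-\frac34,\frac34]\times[-\frac54,\frac54]$. Chebyshev's inequality for $F$ therefore gives the required lower bound for $\mathcal C(Q)$.

Divide each vertical side of $Q$ into $N$ equal intervals. By (M1), $\mathcal C(Q)\le\sum_{I,I'}\mathcal C(I,I')$, where $\mathcal C(I,I')$ is the conductance in $Q$ between a left and a right interval. These variables are increasing in $g$, and are therefore positively associated [Pi]. Hence, for every $s$, some pair satisfies
$$\mathbb P\big(\mathcal C(I,I')<s/N^2\big)\le\mathbb P(\mathcal C(Q)<s)^{1/N^2}.$$

Let $p,q$ be the midpoints of $I,I'$, moved horizontally out of $Q$ by $1/N$. Put $\Psi(z)=\frac b\pi\log\frac{z-p}{q-z}$. Then $|\operatorname{Im}\Psi|<b$ on $Q$. If $N=N(R)$ is large, then $\operatorname{Re}\Psi<-l$ on $I$ and $\operatorname{Re}\Psi>l$ on $I'$. Thus $\Psi$ maps every curve from $I$ to $I'$ to a curve containing a crossing of $R$. Now (M1), (M3) and Lemma 2.5 prove (3.1).

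*Step 2: the variance.* Let $\bar\mu$ be the average over $z\in B_{1/4}$ of the energy measures of the squares $B(z,1)$, each normalized to mass one. Put $m_{y,t}=\bar\mu(B(y,2t))$. Stationarity modulo constants gives $\mathbb Em_{y,t}\le Ct^2$.

By (2.2), the Malliavin derivative satisfies $0\le D_{y,t}F\le Ct^{-3/2}m_{y,t}$ for $\varepsilon\le t\le1$. The remaining values of $t$ contribute at most $C$ to $\|DF\|^2$, because the corresponding part of $h_\varepsilon$ has bounded variance on $B_2$. For the Ornstein–Uhlenbeck semigroup $(P_s)$ we have
$$\operatorname{Var}F=2\int_0^\infty e^{-2s}\,\mathbb E\|P_sDF\|^2\,ds.$$
Since $0\le m_{y,t}\le1$, hypercontractivity gives
$$\mathbb E(P_sm_{y,t})^2\le\min\big\{\mathbb Em_{y,t}^2,\ (\mathbb Em_{y,t})^{1+\tanh s}\big\}.$$
Using $\int m_{y,t}\,dy=16t^2$, we obtain
$$\sigma(\varepsilon)^2\le C+C\int_\varepsilon^1\min\Big\{\mathbb E\sup_ym_{y,t},\ \frac1{1+\log(1/t)}\Big\}\frac{dt}t. \tag{3.2}$$

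Fix $\varepsilon_0>0$ and put $\Sigma=1+\sup_{\varepsilon_0\le\varepsilon\le1}\sigma(\varepsilon)$. This is finite by (3.2). Let $\varepsilon\geq\varepsilon_0$. A circuit in a square annulus can be made from four lengthwise crossings of rectangles, and a crossing of the annulus crosses one of four rectangles. Hence (3.1), (M1), (M2) and scaling give
$$\mathbb P\big(\Theta(x,r_k)\le e^{C\Sigma}\big)\ge1-\eta_0\qquad\text{if }r_k\ge10\varepsilon.$$

At each such good scale, Lemma 2.4(b) reduces the energy by a factor $1-e^{-C\Sigma}$, simultaneously for all the squares $B(z,1)$. By (2.1),
$$\mathbb E\sup_ym_{y,t}\le\exp(-Ne^{-C\Sigma})+Cr_N\qquad\text{for }\varepsilon\le t\le r_{2N+1}.$$
Inserting this in (3.2) yields
$$\sigma(\varepsilon)^2\le C+C\sum_{N\ge1}\min\big\{N^{-1},\ \exp(-Ne^{-C\Sigma})+r_N\big\}\le C\Sigma.$$
For the last inequality, split the sum at $N=e^{3C\Sigma}$. Thus $\Sigma^2\le C\Sigma$, with a constant independent of $\varepsilon_0$. So $\sigma$ is bounded, and (3.1) gives tightness.

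*Step 3: moments.* Let $r\ge\varepsilon$ be small. Call $z\in r\mathbb Z^2$ open if the circuits in $B(z,2r)\setminus B(z,r)$ have modulus at least $c$ for the weight $\exp(\gamma g_\varepsilon^{(0,r]})$. This percolation has a bounded range of dependence. By scaling and tightness, its density is as close to one as we wish when $c$ is small.

A Peierls argument shows that, with probability at least $1-Ce^{-c'/r}$, an open path traverses the middle of $R$ and extends beyond both ends. Circuits around neighbouring sites intersect. Hence (M2) gives, for the field $g$,
$$\mathcal C(R)\ge c''r^4\exp\big(-\gamma\sup_R|g_\varepsilon^{(r,1]}|\big).$$
The supremum exceeds $t$ with probability at most $Cr^{-2}\exp(-ct^2/\log(2/r))$. Take $r=t^{-2}$. If $t^{-2}<\varepsilon$, use instead $\mathcal C(R)\ge c\exp(-\gamma\sup_R|g_\varepsilon|)$. In both cases,
$$\mathbb P(\log\mathcal C(R)<-Ct)\le Ce^{-ct^2/\log t}\qquad\text{for large }t.$$
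Duality gives the same bound for the upper tail. ∎

**Corollary 3.2.** There is $\theta>0$ with the following property. Let $O$ be a bounded connected open set, let $K,K'\subset O$ be compact, and let $\eta>0$. There is $L$ such that the following hold on an event of probability at least $1-\eta$, determined by $a|_O$.

- (a) There is a Lipschitz cutoff $0\le\chi\le1$, compactly supported in $O$, with $\chi=1$ on $K$ and $\mathcal E(\chi)\le L$.
- (b) If $K$ and $K'$ have interior points, the curves joining them in $O$ have modulus at least $1/L$.
- (c) Every solution of $\nabla\cdot a\nabla u=0$ in $O$ satisfies $(\operatorname{osc}_Ku)^2\le L\mu(O)$.
- (d) Suppose that $u$ is as in Lemma 2.4 in all squares in $O$ below a fixed size, on which $L$ may depend. Then for $x\in K$ and $s\ge\varepsilon$ with $B(x,s)\subset O$,
$$\operatorname{osc}_{B(x,s)}u\le Ls^\theta\operatorname{osc}_Ou,\qquad\mu(B(x,s))\le Ls^\theta\mu(O).$$

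*Proof.* For (a), take the maximum of the cutoffs of finitely many small annuli. For (b), apply (M2) to a chain of rectangles. For (c), apply Lemma 2.4(a) along a chain of small squares. In each case Theorem 3.1 bounds the moduli involved.

For (d), choose $L_0$ with $\mathbb P(\Theta(x,r)\le L_0)\ge1-\eta_0/2$ for all $r\geq\varepsilon$. Apply (2.1) for all large $N$ with $r_{2N}\ge10\varepsilon$, and iterate Lemma 2.4(b) and (c). For a given centre, the condition in Lemma 2.4(c) excludes at most one scale. ∎

## 4 Comparison of two regularizations

In this section we introduce the optimal comparison constant and study the configurations in which it is nearly attained.

Fix two sequences of regularizations of the same field $h$, indexed by $n$, whose scales tend to zero. Objects belonging to the second sequence carry a tilde. We suppress $n$ and write $o(1)$ for terms that tend to zero in probability. Define
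$$\lambda=\inf\big\{l:\ \mathbb P(\tilde J>lJ)\to0\text{ for every condenser problem}\big\}.$$

**Lemma 4.1.** We have $\lambda<\infty$.

*Proof.* Fix a problem and a large $N$. Call $k$ good for $x$ if $\widetilde{\operatorname{cap}}\,A_1\le L\operatorname{circ}A_2$ at radius $r_k$. By Theorem 3.1, we can choose $L$ independently of the problem so that (2.1) applies.

Call $k$ doubling for $x$ if $\mu(B(x,3r_k))\le100^{10}\mu(B(x,r_k/10))$. Suppose a grid point has no good doubling scale. Since $3r_{k+1}\le r_k/10$, its largest good $k$ satisfies $\mu(B(x,3r_k))\le Cr_N^5J$. We keep all these squares; there are $O(r_N^{-4})$ of them. For the other grid points, choose a good doubling scale and apply Vitali's lemma to the squares $B(x,r_k/10)$.

For large $N$ we obtain good squares $B(x_i,s_i)$ that cover the closure of $\mathbb R^2\setminus K_0$ and satisfy
$$\sum_i\mu(B(x_i,3s_i))\le2\cdot100^{10}J.$$

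Let $\omega_i=\operatorname{osc}_{B(x_i,2s_i)}u$. Let $\chi_i$ be a smooth cutoff across the corresponding annulus $A_1$, with $\tilde{\mathcal E}(\chi_i)\le2\,\widetilde{\operatorname{cap}}\,A_1$. Put $\varrho=\max_i\omega_i|\nabla\chi_i|$. Lemma 2.4(a) gives $\int\tilde a\varrho^2\le CJ$, with $C$ independent of the problem.

Follow a curve from a point of $B(x_i,s_i)$ until it leaves $B(x_i,2s_i)$. This part has $\varrho$-length at least $\omega_i$, and $u$ changes along it by at most $\omega_i$. Repeat from the exit point, noting that $u$ is constant outside the cover. It follows that the $\varrho$-distance between $K_j$ and $K_l$ is at least $|V_j-V_l|-\max_i\omega_i$.

By Corollary 3.2(d), this is at least $|V_j-V_l|/2$ with probability close to one, when $N$ and then $n$ are large. The function $\min_j(V_j+2\operatorname{dist}_\varrho(K_j,\cdot))$ is then a competitor with $\tilde a$-energy at most $4CJ$. ∎

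Thus every problem satisfies
$$\tilde J\le(\lambda+o(1))J. \tag{4.1}$$
By the Cameron–Martin theorem, this remains true for $h+\phi$ with $\phi\in C_c^\infty$. For fixed electrodes it holds uniformly in the values $V_i$. Indeed, $J$ and $\tilde J$ are quadratic forms in the values, comparable in probability to $\max|V_i-V_j|^2$ by Corollary 3.2(a),(b), so it suffices to check a finite net.

Fix a problem and $r>0$, and put $\mathcal D=\lambda J-\tilde J$. A *cell* is a point $z\in r\mathbb Z^2$ such that $B(z,11r)$ misses the electrodes. A *cell event* is an event determined by $h$ modulo constants on $B(z,11r)$. Write
$$\phi_z=\phi((\cdot-z)/r),\qquad a_z=e^{\gamma h^\circ(z,5r)}.$$
We always let $n\to\infty$ with the problem and $r$ fixed. In particular, the regularizations of $\phi_z$ converge uniformly to $\phi_z$.

**Lemma 4.2.** Let $\phi$ be smooth and supported in $B_3$, and let $\delta\le1$. On the event $\{|\mathcal D|\le\delta J\}$,
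$$\sum_z|(\lambda\mu-\tilde\mu)(\phi_z)|\le(C_\phi\sqrt\delta+o(1))J,$$
where $C_\phi$ depends neither on the problem nor on $r$.

*Proof.* Let $f=\sum_z\pm\phi_z$ and $t=\sqrt\delta$. Then $|f|\le C_\phi$, and (2.2) gives
$$J(e^{tf}a)\le J+t\mu(f)+C_\phi t^2J,\qquad\tilde J(e^{tf}\tilde a)\ge\tilde J+t\tilde\mu(f)-C_\phi t^2\tilde J.$$
Apply (4.1) to $h+tf/\gamma$ for each of the finitely many choices of signs. We get $t(\tilde\mu-\lambda\mu)(f)\le\mathcal D+(C_\phi t^2+o(1))J$. Now maximize over the signs. ∎

For distinct $p,q\in B_3$, define the voltage mismatch
$$v_z=(u-\tilde u)(z+rp)-(u-\tilde u)(z+rq).$$

**Lemma 4.3.** Given $p,q$ and $\eta>0$, there are $\delta>0$ and cell events $\mathcal H_z$, of probability at least $1-\eta$ for large $n$, such that on $\{|\mathcal D|\le\delta J\}$,
$$\sum_z1_{\mathcal H_z}a_zv_z^2\le(\eta+o(1))J.$$
The sum is always at most $C(J+\tilde J)$. The constants $\delta$ and $C$ depend neither on the problem nor on $r$.

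*Proof.* We may treat separately the finitely many sublattices on which the squares $B(z,11r)$ are disjoint. Use coordinates in which $z=0$, $r=1$ and $a_z=1$.

For small $s$, let $\mathcal H_z$ be the event that

- Corollary 3.2(c),(d) hold in the cell for both weights, with constant $L$;
- $\Theta(p,s)\le L$ and $\Theta(q,s)\le L$;
- the curves in $B_{10}$ from $B(p,s)$ to $B(q,s)$ have $\tilde a$-modulus at least $s^{\theta/2}$.

The last condition has probability tending to one as $s\to0$. To see this, use (M2) to join circuits and crossings in the $O(\log(1/s))$ dyadic annuli around $p$ and $q$. By Theorem 3.1, each of their moduli is $e^{\gamma h^\circ}$ times a variable with bounded negative moments, and the circle averages involved have variance $O(\log(1/s))$. So we can choose $L$, independently of small $s$, such that $\mathbb P(\mathcal H_z)\ge1-\eta$. The final bound in the lemma follows from Corollary 3.2(c).

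In every cell where $\mathcal H_z$ holds, add electrodes $B(p,s)$ and $B(q,s)$ with values $u(p)$ and $u(q)$. Denote the new minimal energies by $J'$ and $\tilde J'$. Subtracting $\chi(u-u(p))$ from $u$, with $\chi$ a cutoff across $B(p,2s)\setminus B(p,s)$, makes $u$ constant on the new electrode. By Lemma 2.4(a), this correction has energy at most $C_L\mu(B(p,3s))\le C_Ls^\theta\mu(B_{10})$. It is orthogonal to $u$. Doing the same at $q$ and in all the cells gives $J'\le J+C_Ls^\theta J$.

Only finitely many configurations of electrodes can occur, so (4.1) applies. The new potential $\tilde u'$ therefore satisfies
$$\tilde{\mathcal E}(\tilde u'-\tilde u)=\tilde J'-\tilde J\le(\delta+C_Ls^\theta+o(1))J.$$
Between the two new electrodes of a cell, $\tilde u'-\tilde u$ changes by at least $|v_z|-C_Ls^\theta\tilde\mu(B_{10})^{1/2}$. The modulus bound now yields
$$\sum_z1_{\mathcal H_z}a_zv_z^2\le C_L\big(s^{-\theta/2}\delta+s^{\theta/2}+o(1)\big)J.$$
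Choose first $s$ and then $\delta$. ∎

## 5 A circuit that measures local conductances

We show that, if $\lambda>1$, some local shift of the field produces either a change of $\mathcal D$ or a voltage mismatch of definite size.

**Proposition 5.1.** Assume $\lambda>1$, and let $N_0,\eta_1>0$. There are

- a number $\eta>0$,
- a finite set $\Phi$ of smooth functions supported in the interior of $B_3$,
- distinct points $p_\phi,q_\phi\in B_3$ for each $\phi\in\Phi$,

all independent of the problem and of $r$, with the following property. For large $n$ there are cell events $\mathcal G_z$ of probability at least $1-\eta_1$ such that, on $\mathcal G_z$, the condition
$$(\mu+\tilde\mu)(B(z,10r))\le N_0\,\mu(B(z,r)) \tag{5.1}$$
implies
$$\sum_{\phi\in\Phi}\Big(|\mathcal D(h+\phi_z)-\mathcal D(h)|+a_zv_z^2(h+\phi_z)\Big)\ge\eta\,\mu(B(z,r)). \tag{5.2}$$
Here $v_z$ is taken at the points $p_\phi,q_\phi$.

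*Proof.* Take $z=0$, $r=1$ and $a_z=1$. After multiplying the values $V_i$ by a constant, we may assume $\mu(B_1)=1$.

Each step below uses Theorem 3.1 and Corollary 3.2 for finitely many deterministic sets in $B_{10}$, for both weights. We choose the constants of each step so that its requirements fail with probability at most $\eta_1/5$. The event $\mathcal G_z$ is that all requirements hold. Upper bounds stated for $a$ also hold for $\tilde a$.

*Step 1: changes inside $B_3$.* Let $J^N$ be the minimal energy when $B_3$ is removed from the domain of integration, and let $u^N$ be the minimizer. Let $J^S$ be the minimal energy when functions must be constant on $B_3$. Flattening $u$ with a cutoff gives $J^S\le J+C$.

Write $\mathcal E_{\rm out}$ for the energy outside $B_3$, and put $f=u-u^N$. Then $J=\mu(B_3)+J^N+\mathcal E_{\rm out}(f)$. Let $\chi=1$ on $B_4$, with support in $B_5$, and let $c$ be a value of $f$ on $B_5\setminus B_4$. The function $(1-\chi)(f-c)+c$ is an admissible variation of $u$. By Corollary 3.2(a),(c),
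$$\mathcal E_{\rm out}(f)=\mathcal E_{\rm out}(u,f)=\mathcal E_{\rm out}(u,\chi(f-c))\le C\,\mathcal E_{\rm out}(f)^{1/2}.$$
Hence $J^S-J^N\le C$.

Now modify the medium inside $B_3$ in any way: change the weight, remove a set, or require functions to be constant on some sets. The new minimal energy lies in $[J^N,J^S]$. It equals $J^N+\mathcal E_{\rm out}(u'-u^N)$ plus the new energy inside $B_3$, where $u'$ is the new minimizer. Thus $u'$ has energy at most $C$ in $B_{10}$. By Corollary 3.2(c) and the maximum principle, $\operatorname{osc}_{B_8}u'\le C$. These bounds do not depend on the modification.

*Step 2: an ideal circuit with nonzero voltage.* Let $b\le1/10$ and $t\in[0,b]$. Take well separated points $p,q\in\partial B_2$. Remove $H=B_{2-t}$ and require functions to be constant on the two *pads* $B(p,b+t)$ and $B(q,b+t)$. The minimal energy when the pad values differ by $v$ is a quadratic polynomial,
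$$e_t(v)=J_t+Y_t(v-V_t)^2.$$
We claim that there are $c_1,b>0$ and a finite set of pairs $(p,q)$ such that, for every $t$, one of the pairs has $|V_t|\ge c_1$.

Let $u^0$ be the minimizer with $H$ removed and no pads, and put $s=\operatorname{osc}_{\partial H}u^0$. Add a constant so that $u^0$ vanishes at a point of $\partial H$. Let $T$ be truncation to $[-s,s]$, and let $\chi=1$ on $B_3$, with support in $B_4$.

The function $u^0-\chi T(u^0)$ vanishes on $\partial H$. Extended by zero, it is a competitor for $J$. Its energy is the energy of $u^0$ plus that of $\chi T(u^0)$, all energies being taken outside $H$. On the other hand, $J$ exceeds the energy of $u^0$ by at least $\mu(H)\ge1$. Thus $\chi T(u^0)$ has energy at least one.

Testing the equation for $u^0$ with $\chi^2T(u^0)$, and using Step 1, gives $\int\chi^2a|\nabla T(u^0)|^2\le Cs$. Hence $1\le C(s+s^2)$, and so $s\ge2c_1$ for some $c_1>0$.

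By Corollary 3.2(d), choose $b$ so that $u^0$ oscillates by at most $c_1/2$ on every square of radius $20b$ centred on $\partial H$. Take $p$ and $q$ from a $b$-net of $\partial B_2$, close to the points of $\partial H$ where $u^0$ is largest and smallest. They are more than $10b$ apart, and Lemma 2.3 gives $V_t\ge c_1$. This proves the claim. For all pairs in the net that are more than $10b$ apart, Step 1 and Corollary 3.2(b) give $|V_t|\le C$ and $Y_t\ge1/L$.

*Step 3: a favourable rectangle.* Call $(R^-,R^+)$ a *pair* for a crossing direction if the two rectangles are concentric and $R^+$ is strictly shorter in that direction and strictly wider in the other. We claim that there is a finite list of pairs in $B_1$ such that, with probability as close to one as we wish, one of them satisfies
$$\tilde{\mathcal C}(R^+)\le\sqrt\lambda\;\mathcal C(R^-). \tag{5.3}$$

Take concentric rectangles $R_0,\dots,R_M$ in $B_1\setminus B_{1/2}$, with strictly decreasing widths and strictly increasing heights, and with $R_0$ and $R_M$ independent of $M$. Their horizontal conductances increase and their vertical conductances decrease. By Theorem 3.1, the total variation of the logarithms has bounded expectation. So for large $M$ there is $0<j<M$ such that, with probability at least $3/4$, both $\tilde a$-conductances change by a factor at most $\sqrt\lambda$ between $R_j$ and $R_{j\pm1}$.

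By (M4) and the symmetry $h\mapsto-h$, the probabilities of $\tilde{\mathcal C}(R_j)\le\mathcal C(R_j)$ for the two directions add up to at least one. Hence, with probability at least $1/4$, (5.3) holds with $R^-=R_j$ and one of $R^+=R_{j\pm1}$.

Repeat this for the copies of the rectangles scaled by $r_1,\dots,r_N$, and apply part 2 of Lemma 2.2. This proves the claim. Increasing $L$, we also require all conductances in the list to lie in $[1/L,L]$. Choose $\tau_0\in(0,1)$ with $\lambda/(1+\tau_0L^2)\ge\lambda^{3/4}$.

*Step 4: realizing the circuit by a smooth shift.* For each pair of pads, $J_t$ and $\tilde J_t$ are increasing in $t$, with total variation at most $C$. Given $\kappa>0$, a sufficiently fine deterministic partition of $[0,b]$ therefore contains an interval $[t,t']$ on which all these functions increase by at most $\kappa$. Since $e_t\le e_{t'}$, we also have
$$|V_{t'}-V_t|,\ |\tilde V_{t'}-\tilde V_t|\le\sqrt{L\kappa}.$$
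Choose the pads from Step 2 for this $t$, and a pair satisfying (5.3). We describe the construction for horizontal crossings.

Let $t''=(t+t')/2$. Let $R'$ be concentric with $R^+$, of the same horizontal extent, and of height strictly between those of $R^-$ and $R^+$. Attach a rectangular *plate* to each entire vertical side of $R^+$, extending beyond the corresponding end of $R^-$. Join the plates to the pads of radius $b+t'$ by two disjoint tubes in $B_{2-t'}$ that avoid $R^+$.

This gives two disjoint closed sets $U^\pm$, each consisting of a pad, a tube and a plate. In their interiors choose connected compact *cores* $U_0^\pm$. Each core contains the pad of radius $b+t$ and the corresponding vertical side of $R^-$.

For large $A$ and $\tau\in\{\tau_0,1/A\}$, choose a smooth positive function $w_\tau$, equal to one outside a compact subset of the interior of $B_3$, such that:

- $w_\tau=A$ on a neighbourhood of the cores that does not depend on $A$;
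- $w_\tau\ge\tau$ on $R^-$, and $w_\tau\ge1$ outside $B_{2-t}$;
- $w_\tau\le1$ outside $U^+\cup U^-$, and $w_\tau\le\tau$ on $R'$;
- $w_\tau\le1/A$ on $B_{2-t''}\setminus(U^+\cup U^-\cup R')$.

These conditions are compatible, and we impose them on slightly larger sets. They then also hold after regularizing $\phi=\gamma^{-1}\log w_\tau$, for large $n$. Let $\Phi$ consist of these functions for all the finitely many possible choices, and let $p_\phi,q_\phi$ be the pad centres.

Let $J(w_\tau)$ be the minimal energy for $h+\phi$, and let $v$ be the difference of its potential between $p$ and $q$. We claim that
$$e_t(v)+\tau\mathcal C(R^-)v^2-\frac C{\sqrt A}\le J(w_\tau)\le J_{t'}+\tau\mathcal C(R^+)V_{t'}^2+\frac CA, \tag{5.4}$$
with $C$ independent of $A$.

For the lower bound, Step 1 shows that the potential has $a$-energy at most $C/A$ near the cores. By Corollary 3.2(c), its oscillation there is at most $C/\sqrt A$. We can thus make it constant on the pads of radius $b+t$ by subtracting a function of $a$-energy at most $C/A$. So its energy outside $B_{2-t}$ is at least $e_t(v)-C/\sqrt A$. Its energy in $R^-$ is at least $\tau\mathcal C(R^-)(|v|-C/\sqrt A)_+^2$. These two bounds give the left inequality.

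For the upper bound, let $u_{t'}$ be the minimizer for $J_{t'}$, with pad values $V^\pm$. By Corollary 3.2(a), there is a bounded function $f_1$ of bounded energy that equals $V^\pm$ on $U^\pm$. Let $f_2$ be the minimizer on $R^+$ with values $V^\pm$ on its vertical sides, extended by these constants to the plates.

Combine $f_2$ and $f_1$ using a cutoff that equals one on $R'$ and is supported in the union of $R^+$ and the plates. Then combine the result with $u_{t'}$ using a cutoff across $B_{2-t''}\setminus B_{2-t'}$. The competitor so obtained is constant on each of $U^\pm$. Its energy is at most $J_{t'}$ outside $B_{2-t''}$, at most $\tau\mathcal C(R^+)V_{t'}^2$ on $R'$, and at most $C/A$ elsewhere. This proves (5.4).

*Step 5: conclusion.* We write $\simeq$, $\lesssim$ and $\gtrsim$ for relations that hold up to an additive error which can be made arbitrarily small by choosing first $\kappa$ small and then $A$ large.

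For $\tau=1/A$, (5.4) gives $J(w_{1/A})\simeq J_t$ and $v\simeq V_t$, and likewise for $\tilde a$. The voltage mismatch of this shift is therefore $\simeq V_t-\tilde V_t$. For $\tau=\tau_0$, minimizing the left side of (5.4) over $v$ gives the first of the two bounds
$$J(w_{\tau_0})\gtrsim J_t+\frac{\tau_0\mathcal C(R^-)V_t^2}{1+\tau_0L^2},\qquad\tilde J(w_{\tau_0})\lesssim\tilde J_t+\tau_0\tilde{\mathcal C}(R^+)\tilde V_t^2.$$
Together with (5.3), they imply
$$\mathcal D(w_{\tau_0})-\mathcal D(w_{1/A})\gtrsim\tau_0\mathcal C(R^-)\big(\lambda^{3/4}V_t^2-\lambda^{1/2}\tilde V_t^2\big).$$
Since $c_1\le|V_t|\le C$, either $|V_t-\tilde V_t|$ or the right side is bounded below by a positive constant independent of $\kappa$ and $A$. In both cases (5.2) follows. ∎

## 6 Convergence of the elliptic problem

We combine the last two sections to prove that the limit is unique.

**Theorem 6.1.** Let $\gamma>0$. For every condenser problem $P$, as $\varepsilon\to0$, the minimal energy converges in probability to a limit $J_h(P)\in(0,\infty)$. The potential converges in probability, uniformly on $\mathbb R^2$, to a continuous function $u_{h,P}$. Both limits are measurable functions of $h$ and do not depend on the regularizations.

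*Proof.* We first show that $\lambda\le1$. Suppose that $\lambda>1$, and put $\eta_1=10^{-7}\eta_0$.

*Step 1: good cells carry energy.* Suppose that at each scale we are given cell events of probability at least $1-3\eta_1$. Call a cell *good* if its event occurs. We claim that there is $c_0>0$, depending only on the constant $L_0$ in the proof of Corollary 3.2, such that
$$\frac1N\sum_{N<k\le2N}\ \sum_{z\text{ good at scale }r_{k+1}}\mu(B(z,r_{k+1}))\ge c_0J, \tag{6.1}$$
with probability tending to one as $n\to\infty$ and then $N\to\infty$.

Call $k$ good for $x$ if $\Theta(x,r_k)\le L_0$ and the events occur for all squares $B(z,r_{k+1})$ that meet the annulus $A_2$ of radius $r_k$ around $x$. There are fewer than $10^6$ such squares, so (2.1) applies.

Let $X_k$ be the union of the squares $B(x,r_{2N+1})$ over the grid points $x$ at distance more than $r_N$ from the electrodes for which $k$ is good. Cover $X_k$ with bounded overlap by squares $B(x,r_k)$ centred at such points. Lemma 2.4(b) then bounds $\mu(X_k)$ by $CL_0$ times the inner sum in (6.1). Moreover, $\sum_k\mu(X_k)$ is at least $N/2$ times the energy at distance more than $2r_N$ from the electrodes.

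It remains to check that the energy near the electrodes is small. Near $K_i$ we have $|u-V_i|\le\omega$, with $\omega$ small by Corollary 3.2(d). Let $T$ be truncation to $[-\omega,\omega]$, and let $\chi_j$ be a cutoff equal to one on $K_j$ and zero on the other electrodes. Then
$$\mu(\{|u-V_i|\le\omega\})=\mathcal E(u,T(u-V_i))=\sum_jT(V_j-V_i)\,\mathcal E(u,\chi_j).$$
This is $O(\omega)$ in probability, whereas $J$ is bounded below in probability. This proves (6.1).

*Step 2: the constants.* Choose $N_0$ so large that, whenever $\tilde J\le(\lambda+1)J$, the cells violating (5.1) contribute at most $c_0J/2$ to each inner sum in (6.1). This is possible because the squares $B(z,10r)$ have bounded overlap. Let $\eta$, $\Phi$ and $\mathcal G_z$ be given by Proposition 5.1.

Choose $L_1$ so that, with probability at least $1-\eta_1$, we have $|(h,\phi_z)_\nabla|\le L_1$ for all $\phi\in\Phi$. The Cameron–Martin formula gives, for nonnegative $\Xi$ defined modulo constants and $t\in[0,1]$,
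$$\mathbb E\big[1_{\{|(h,\phi_z)_\nabla|\le L_1\}}\Xi(h+t\phi_z)\big]\le C_1\mathbb E\,\Xi(h). \tag{6.2}$$

Let $\eta_2>0$ be small. For each $\phi$, apply Lemma 4.3 to $p_\phi,q_\phi$ with parameter $\eta_2$. This gives events $\mathcal H_z^\phi$ and a common $\delta\le\eta_2^2$. By the Cameron–Martin formula and Cauchy–Schwarz, for small $\eta_2$ we have $h+\phi_z\in\mathcal H_z^\phi$ for all $\phi$, with probability at least $1-\eta_1$. Call a cell good if this event, the bound by $L_1$, and $\mathcal G_z$ all hold.

By the definition of $\lambda$, there are a problem and a subsequence along which $\tilde J/J$ converges in law to a distribution that charges $[\lambda-\delta/2,\lambda]$. Choose $\delta_1\in(\delta/2,\delta)$ such that $\lambda-\delta_1$ is not an atom, and choose $\delta_2\in(\delta_1,\delta)$ close to $\delta_1$. The events
$$\mathcal A=\{|\mathcal D|<\delta_1J\},\qquad\mathcal A'=\{|\mathcal D|<\delta_2J\}$$
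then satisfy $\liminf\mathbb P(\mathcal A)>0$ and $\mathbb P(\mathcal A')\le2\mathbb P(\mathcal A)$ for large $n$.

*Step 3: shifting the field.* Let $\mathcal S$ be the event that (6.1) holds and that $(\mu+\tilde\mu)(B(z,4r))\le\delta'J$ for all cells at the scales in (6.1). For any $\delta'>0$, Step 1 and Corollary 3.2(d) allow us to fix $N$ so that $\mathbb P(\mathcal A\cap\mathcal S)\ge\mathbb P(\mathcal A)/2$ for large $n$. By (2.2), we can choose $\delta'$ so that on $\mathcal A\cap\mathcal S$,
$$h+t\phi_z\in\mathcal A',\qquad J(h+t\phi_z)\le2J(h)\qquad\text{for all }z,\ \phi\in\Phi,\ t\in[0,1].$$

Define
$$\Xi_z^\phi=1_{\mathcal A'}\frac{|(\lambda\mu-\tilde\mu)(\phi_z)|}J,\qquad\hat\Xi_z^\phi=1_{\mathcal A'\cap\mathcal H_z^\phi}\frac{a_zv_z^2}J.$$
The derivative of $\mathcal D(h+t\phi_z)$ in $t$ is $\gamma(\lambda\mu-\tilde\mu)(\phi_z)$, up to the vanishing error from regularizing $\phi_z$. On $\mathcal A\cap\mathcal S$, every good cell satisfying (5.1) therefore obeys, by (5.2),
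$$\eta\,\frac{\mu(B(z,r))}J\le2\sum_{\phi\in\Phi}\Big(\gamma\int_0^1\Xi_z^\phi(h+t\phi_z)\,dt+\hat\Xi_z^\phi(h+\phi_z)\Big)+o(1).$$

Sum over these cells, average over the scales, take expectations and apply (6.2). The sums of $\Xi_z^\phi$ and $\hat\Xi_z^\phi$ over $z$ are bounded, so Lemmas 4.2 and 4.3 control their expectations. We obtain
$$\tfrac14\eta c_0\,\mathbb P(\mathcal A)\le C_2\eta_2\,\mathbb P(\mathcal A')+o(1).$$
Here $\eta$, $c_0$ and $C_2$ do not depend on $\eta_2$. For small $\eta_2$ this is a contradiction, so $\lambda\le1$.

*Step 4: convergence.* Exchanging the two sequences gives $\tilde J/J\to1$ in probability. The sequences were arbitrary, and $\log J$ is tight. Hence $J$ converges in probability, and the limit is independent of the regularizations.

For $x$ outside the electrodes, add a small electrode $B(x,s)$. The minimal energy of the enlarged problem is a quadratic polynomial in the value on this electrode. Its coefficients converge, and the leading one has a positive limit. So the minimizing value converges. By Lemma 2.3, this value differs from $u(x)$ by at most $\operatorname{osc}_{B(x,s)}u$. Corollary 3.2(d) now gives convergence of $u(x)$ and upgrades it to uniform convergence. ∎

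**Corollary 6.2 (Conformal invariance).** Let $\Psi$ be conformal on a simply connected neighbourhood of the closure of $\mathbb R^2\setminus K_0$, and let $\Psi P$ be the image problem. Then, almost surely,
$$J_{h\circ\Psi}(P)=J_h(\Psi P),\qquad u_{h\circ\Psi,P}=u_{h,\Psi P}\circ\Psi\quad\text{on }\mathbb R^2\setminus K_0.$$

*Proof.* On compact subsets, and modulo constants, the law of $h\circ\Psi$ is absolutely continuous with respect to that of $h$. So Theorem 6.1 applies to $h\circ\Psi$. If $h_\varepsilon$ is a regularization of $h$, then $h_\varepsilon\circ\Psi$ is locally a regularization of $h\circ\Psi$, at scale $C\varepsilon$ and with a larger $\Lambda$. For these regularizations the identities hold exactly, by a change of variables. ∎

## 7 Scaling limit and long-time behaviour of the diffusion

In this section we prove (1.2) and (1.3). Let $\gamma\in(0,2)$, let $\rho$ be a smooth probability density supported in $B_1$, and put $\rho_\varepsilon=\varepsilon^{-2}\rho(\cdot/\varepsilon)$ and $h_\varepsilon=h*\rho_\varepsilon$. Define
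$$\zeta=2+\frac{\gamma^2}2,\qquad\kappa_\varepsilon=\exp\Big(\frac{\gamma^2}2\iint\log|x-y|\,\rho_\varepsilon(x)\rho_\varepsilon(y)\,dx\,dy\Big)=\kappa_1\varepsilon^{\gamma^2/2}.$$

We use the following facts about Gaussian multiplicative chaos [Be, RV]. The measures $M_\varepsilon=\kappa_\varepsilon e^{\gamma h_\varepsilon}dx$ converge vaguely in probability to a measure $M$ that does not depend on $\rho$. This measure has full support, has no atoms, and is singular with respect to Lebesgue measure. The masses $M_\varepsilon(B_R)$ are bounded in $L^p$ for some $p>1$.

Let $Q_x^\varepsilon$ be the quenched law of $Y_t^\varepsilon=X^\varepsilon_{t/\kappa_\varepsilon}$, started at $x$. Averaged over the field, $r^{-1}Y^\varepsilon_{r^\zeta t}$ has the law of $Y^{\varepsilon/r}_t$.

For an open square $D$, let $G_D^\varepsilon$ be the Dirichlet Green function of $-\nabla\cdot a\nabla$. The potential operator of $Y^\varepsilon$, killed on leaving $D$, is
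$$\mathcal R_D^\varepsilon f(x)=2\int_D G_D^\varepsilon(x,y)f(y)\,M_\varepsilon(dy).$$

**Lemma 7.1.** For every $f\in C(\bar D)$, the function $\mathcal R_D^\varepsilon f$ converges in probability in $C(\bar D)$ to a limit $\mathcal R_Df$ that does not depend on $\rho$. Moreover, $\mathcal R_D1>0$ in $D$.

*Proof.* Let $x_j$ be a point of $2^{-j-3}\mathbb Z^2$ nearest to $x$. Let $m_j(x)$ be the smaller of two moduli: that of the circuits in $B(x_j,4\cdot2^{-j})\setminus B(x_j,2\cdot2^{-j})$, and that of the crossings of $B(x_j,10\cdot2^{-j})\setminus B(x_j,2^{-j})$.

For $t=G_D^\varepsilon(x,y)$, the set $\{G_D^\varepsilon(x,\cdot)\ge t\}$ connects $x$ to $y$ and has capacity $1/t$ in $D$. If $y\notin B(x,2^{-k})$, it meets every circuit of level $k+3$. By (M2) and Cauchy–Schwarz,
$$G_D^\varepsilon(x,y)\le C\sum_{j_0\le j\le k+3}\frac{1+j^2}{m_j(x)}, \tag{7.1}$$
where $j_0$ is chosen so that the circuits of level $j_0$ lie outside $D$.

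Thus $G_D^\varepsilon$ is bounded in probability away from the diagonal. By Corollary 3.2(d), it is also asymptotically equicontinuous there.

Consider the problem with value $1$ on $B(x,s)$ and $0$ on $D^c$. For this problem $u(y)/J$ is an average of $G_D^\varepsilon(\cdot,y)$ over $\partial B(x,s)$. By Theorem 6.1, $G_D^\varepsilon$ therefore converges in probability, uniformly away from the diagonal, to a continuous function $G_D$. The capacity identity for level sets also gives $\max_{\partial B(x,s)}G_D^\varepsilon(x,\cdot)\ge1/J$. By Corollary 3.2(a), $G_D(x,\cdot)$ is therefore not identically zero for any $x\in D$.

It remains to control the diagonal. By (7.1),
$$\int_{B(x,s)}G_D^\varepsilon(x,y)M_\varepsilon(dy)\le C\sum_{j\ge j_0}\frac{1+j^2}{m_j(x)}\,M_\varepsilon\big(B(x,s\wedge2^{4-j})\big).$$
If $2^{-j}\ge\varepsilon$, then scaling, Theorem 3.1 and Hölder's inequality give
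$$\mathbb E\big[m_j(x)^{-1}M_\varepsilon(B(x_j,2^{5-j}))\big]\le C2^{-j\zeta}.$$
There are $O(4^j)$ possible points $x_j$. So the supremum over $x$ of the $j$-th term has expectation at most $C(1+j^2)2^{-j\gamma^2/2}$, which is summable.

If $2^{-j}<\varepsilon$, the $j$-th term is at most $C(1+j^2)4^{-j}\exp(\gamma\operatorname{osc}_{B(x,20\varepsilon)}h_\varepsilon)$. These oscillations are $O(\sqrt{\log(1/\varepsilon)})$ in probability, uniformly in $x\in D$. So these terms contribute $o(1)$.

Finally, each fixed term tends to zero in probability, uniformly in $x$, as $\varepsilon\to0$ and then $s\to0$, because $M$ has no atoms. This proves the convergence. Positivity follows because $M$ has full support. ∎

Write $\tau_O$ for the exit time from $O$.

**Lemma 7.2.** For every compact $K$ and every $s>0$,
$$\lim_{t\to0}\limsup_{\varepsilon\to0}\ \mathbb E\sup_{y\in K}Q_y^\varepsilon(\tau_{B(y,s)}\le t)=0.$$

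*Proof.* Call $k$ good for $x$ if the mean exit time from $B(x,3r_k)\setminus B(x,r_k)$ is at most $Lr_k^\zeta$ from every point, and at least $r_k^\zeta/L$ from every point of $\partial B(x,2r_k)$. This event is attached to $(x,k)$. Compare the annulus with a larger square and with finitely many smaller squares. Lemma 7.1 and scaling then give an $L$ for which the event has probability at least $1-\eta_0$ when $\varepsilon/r_k$ is small.

At a good scale, the Markov property bounds the second moment of the exit time by $2L^2r_k^{2\zeta}$. By the Paley–Zygmund inequality, starting from $\partial B(x,2r_k)$, the exit time exceeds $r_k^\zeta/(2L)$ with probability at least $1/(8L^4)$.

Let $r_N<s$. Before leaving $B(y,s)$, the process crosses all annuli with $k\in(N,2N]$ around the grid point nearest to $y$. On the event (2.1), the strong Markov property gives
$$Q_y^\varepsilon\big(\tau_{B(y,s)}\le r_{2N}^\zeta/(2L)\big)\le\big(1-1/(8L^4)\big)^{N/2}.$$
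Let $N\to\infty$. ∎

**Theorem 7.3.** Let $\gamma\in(0,2)$. There are probability measures $(Q_x)_{x\in\mathbb R^2}$ on $C([0,\infty),\mathbb R^2)$, measurable with respect to $h$ and independent of $\rho$, with the following properties.

1. As $\varepsilon\to0$, $Q_x^\varepsilon\to Q_x$ weakly, locally uniformly in $x$, in probability.
2. Almost surely, $(Q_x)$ defines a conservative strong Markov process $Y$ that is symmetric with respect to $M$ and leaves every bounded set.
3. Under the annealed law started at $0$, the process $Y$ is self-similar with index $1/\zeta$, and (1.3) holds.

*Proof.* By Lemma 7.2 and scaling, for compact $K$ and $T<\infty$,
$$\lim_{R\to\infty}\ \sup_{\varepsilon\le1}\ \mathbb E\sup_{x\in K}Q_x^\varepsilon(\tau_{B_R}\le T)=0. \tag{7.2}$$
Together with Lemma 7.2 and the strong Markov property, this gives the usual compact containment and modulus of continuity estimates. Consequently, along any sequence $\varepsilon_n\to0$, the laws $Q_x^{\varepsilon_n}$, $x\in K$, lie in a deterministic compact set of probability measures with probability arbitrarily close to one.

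By Lemma 7.1, every sequence has a subsequence along which, almost surely, $\mathcal R_D^\varepsilon$ converges strongly on $C(\bar D)$ and is bounded in norm. The resolvents $\mathcal R_{D,\alpha}^\varepsilon$ have norm at most $\|\mathcal R_D^\varepsilon\|$. Expanding the resolvent equation in a Neumann series, in finitely many steps of fixed length, shows that they converge strongly for every $\alpha>0$. Hence, for $f_i\in C_b$ and $\alpha_i>0$, the functions
$$\mathcal R^\varepsilon_{D,\alpha_1}\big(f_1\,\mathcal R^\varepsilon_{D,\alpha_2}(f_2\cdots\mathcal R^\varepsilon_{D,\alpha_m}f_m)\big)$$
converge uniformly in probability.

These functions are the Laplace transforms in time of the finite-dimensional distributions of the killed process. By (7.2), the corresponding transforms of the unkilled process converge in probability, locally uniformly in $x$. A countable family of such transforms separates laws on path space, and hence generates the weak topology on every compact set of laws. Therefore $(Q_x^\varepsilon)$ is Cauchy in probability, locally uniformly in $x$. Its limit depends only on the operators $\mathcal R_D$. This proves part 1.

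The map $x\mapsto Q_x$ is continuous, being a locally uniform limit of continuous maps. The Markov property and symmetry with respect to $M_\varepsilon$ pass to the limit, and continuity in $x$ gives the strong Markov property. Since $\tau_D$ is lower semicontinuous on path space, its mean under $Q_x$ is at most $\mathcal R_D1(x)<\infty$. This proves part 2.

Finally, $R^{-1}Y^1_{R^\zeta t}$ has the same annealed law as $Y_t^{1/R}$. Part 1 therefore gives (1.3), and the limit inherits the scaling relation. ∎

The probabilistic representation of the Kolmogorov equation turns this into a result for the PDE.

**Corollary 7.4.** Let $\gamma\in(0,2)$ and $f\in C_b(\mathbb R^2)$, and let $u^\varepsilon$ be the bounded solution of
$$\partial_tu^\varepsilon=\kappa_\varepsilon^{-1}\big(\tfrac12\Delta+\tfrac\gamma2\nabla h_\varepsilon\cdot\nabla\big)u^\varepsilon,\qquad u^\varepsilon(0,\cdot)=f.$$
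Then $u^\varepsilon(t,x)\to Q_x[f(Y_t)]$ in probability, for every $t\ge0$ and $x\in\mathbb R^2$.

*Proof.* We have $u^\varepsilon(t,x)=Q_x^\varepsilon[f(Y_t)]$, so Theorem 7.3 applies. ∎

**Remark 7.5.** In contrast with the periodic case, the disorder survives in the limit: the invariant measure $M$ is random and singular. Theorem 6.1 also covers $\gamma\ge2$, but we do not identify the time scale in that range. Lattice models and the Brox diffusion with Lévy noise are not treated here.

## Appendix A

*Proof of Lemma 2.4.* Let $\ell$ be a circuit in $A_2$. The set $\bar\Omega\cap B(x,4r)$ is a topological disc. Its intersections with $B(x,2r)$ and with $\partial B(x,4r)$ are connected. Hence some component $\ell'$ of $\ell\cap\bar\Omega$ separates these two sets. If $K$ enters the inner region, it meets $\ell'$. By the maximum principle, all values of $u$ on $B(x,2r)$ are therefore attained on $\ell'$. Thus
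$$\operatorname{osc}_{B(x,2r)}u\le\int_\ell1_\Omega|\nabla u|,$$
and the definition of the modulus gives (a).

Let $c$ be a value of $u$ on $B(x,2r)$, namely the value on $K$ if $K$ meets this square. Test the equation with $\chi^2(u-c)$, where $\chi$ is the optimal cutoff across $A_1$. This gives
$$\mu(B(x,r))\le4\operatorname{cap}A_1\,(\operatorname{osc}_{B(x,2r)}u)^2,$$
and (b) follows from (a).

For (c), let $m$ and $m'$ be the minimum and maximum of $u$ on $B(x,4r)$. The functions $v=\min(u,c)-m$ and $v=m'-\max(u,c)$ are nonnegative supersolutions, also across $K$. Test with $\chi^2/(v+\delta)$, where $\chi$ is the optimal cutoff across $A_3$. This gives
$$\int_{A_2\cap\Omega}a|\nabla\log(v+\delta)|^2\le4\operatorname{cap}A_3.$$
Hence there are circuits for which $\log(v+\delta)$ oscillates on $\ell'$ by at most $2\sqrt\Theta$, up to an arbitrarily small error. Each $\ell'$ contains a point where $u=c$, and there $v$ is maximal. Letting $\delta\to0$, we obtain $v\ge e^{-2\sqrt\Theta}\max v$ on $B(x,2r)$. Adding the two resulting bounds proves (c). ∎

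*Proof of Lemma 2.5.* Let $Z$ be a continuous field. Let $\xi$ be an independent continuous centred Gaussian field with variance at most $v$. By (2.2) and Jensen's inequality, for $p\ge1$,
$$\mathbb E\big[(\mathcal C(Z+\xi)/\mathcal C(Z))^{\pm p}\big]\le e^{p^2\gamma^2v/2}.$$
It therefore suffices to connect the two fields by finitely many relations $Z+\xi\overset{d}{=}Z'+\xi'$, where the added fields are independent and have bounded variance. We can then couple through the common sum.

First let $\Psi=\mathrm{id}$. Let $Z_0,Z_0'$ be the contributions of $t\le\varepsilon$ to the two regularizations. For $k\ge1$, let $Z_k,Z_k'$ be the contributions of $2^{k-1}\varepsilon<t\le2^k\varepsilon$. Then $\operatorname{Var}(Z_k+Z_k')\le C$ and $\operatorname{Var}(Z_k-Z_k')\le C4^{-k}$. The fields
$$\xi_k^\pm=\tfrac12\big(2^{k/2}(Z_k-Z_k')\pm2^{-k/2}(Z_k+Z_k')\big)$$
have variance at most $C2^{-k}$, and
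$$\operatorname{Cov}Z_k+\operatorname{Cov}\xi_k^-=\operatorname{Cov}Z_k'+\operatorname{Cov}\xi_k^+.$$
Independent copies of $\sum_k\xi_k^-$ and $\sum_k\xi_k^+$ give the required relation.

For general $\Psi$, the field $g_\varepsilon'\circ\Psi$ is a regularization of $g\circ\Psi$ at scale $C\varepsilon$, with a larger $\Lambda$. Near $Q$, the covariances of $g\circ\Psi$ and $g$ differ by a smooth symmetric kernel, since $\log|\Psi(x)-\Psi(y)|-\log|x-y|$ is smooth. By a Fourier expansion, such a kernel is the difference of the covariances of two continuous Gaussian fields. This reduces the claim to the case $\Psi=\mathrm{id}$. ∎
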